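\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bH}{\mathbb H}
\newcommand{\bK}{\mathbb K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\K}{\mathsf K}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}

\title{Almost Representations of Real Subhomogeneous $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

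\begin{document}

\begin{abstract}
We give a complete set of obstructions to perturbing an almost representation of a subhomogeneous $C^*$-algebra to a representation of the same size.
The scalars may be real, complex or quaternionic, and the spectrum may have any dimension.
From this we determine which of these algebras are matricially stable, and for which of them $K$-theory is the only obstruction.
For a real noncommutative CW complex the latter happens exactly when the real cells have dimension at most four and the other cells have dimension at most two.
\end{abstract}

\maketitle

\section{Introduction}

Halmos asked in \cite{Hal} whether two self-adjoint contractions that almost commute must be near two that commute, with operator norm estimates independent of the size of the matrices.
Lin proved that they must \cite{Lin}, and Friis and R{\o}rdam found a short proof \cite{FR}.
The answer is negative for three self-adjoint matrices \cite{Dav} and for two unitaries \cite{Voi}.
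For two unitaries the failure is measured by the Bott index \cite{EL}, and this integer is the only obstruction \cite{ELP99,GL}.

Each of these problems asks whether the almost representations of some $C^*$-algebra are near representations.
The algebras that arise are subhomogeneous, meaning that their irreducible representations have bounded dimension.
Eilers, Loring and Pedersen treated two-dimensional noncommutative CW (NCCW) complexes \cite{ELP98,ELP99}.
Enders and Shulman showed that, for finite-dimensional $X$, the answer for $C(X)$ is always positive if and only if $\dim X\le 2$ and $H^2(X;\Q)=0$ \cite{ES}.
In higher dimensions the $K$-theory of the algebra does not detect every obstruction \cite{GL}.
Positive results there have assumed that the spectrum is evenly filled \cite{Lin08}, or have allowed a direct summand to be added \cite{Dad,Wil}.

Time-reversal symmetry in condensed matter physics \cite{LH} leads to the same questions for real $C^*$-algebras.
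Loring and S{\o}rensen proved real versions of Lin's theorem \cite{LSreal}, showed that the Pfaffian--Bott index is the only obstruction for two self-dual unitaries \cite{LStime}, and showed that there is none for two real orthogonal matrices \cite{LS}.
Herrera has given estimates for pairs with these and other symmetries \cite{Her}.
Boersema, Loring and Ruiz found an obstruction for five real symmetric matrices \cite{BLR}.
The introduction of \cite{LS} calls for a general theory, covering real NCCW complexes, in which such results would be examples.

We give such a theory for all separable unital subhomogeneous real $C^*$-algebras.
An \emph{almost representation} of $A$ is a $*$-homomorphism from $A$ to a norm ultraproduct of real matrix algebras.
It is near representations precisely when it lifts to the product.
The algebra is \emph{matricially stable} if every almost representation lifts, which is equivalent to the usual statement with $\e$ and $\delta$.
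Put
\[
\Lambda=\Q\oplus\Q/\Z,\qquad \K(B)=KO_4(B;\Lambda).
\]
A finite-dimensional real representation $\pi$ of $B$ induces $\pi_*\colon\K(B)\to\K(\R)=\Lambda$.
The group of \emph{null classes} is
\[
N(B)=\bigcap_\pi\ker\pi_* .
\]
An almost representation of $A$ that lifts must kill $N(A)$.
We say that \emph{$K$-theory is the only obstruction} for $A$ if the converse holds.

\begin{thm}\label{thm:stable}
Let $A$ be a separable unital subhomogeneous real $C^*$-algebra.
\begin{enumerate}
\item[(a)] $A$ is matricially stable if and only if $N(B)=0$ for every quotient $B$ of $A$.
\item[(b)] $K$-theory is the only obstruction for $A$ if and only if $N(A)\to N(B)$ is onto for every quotient $B$ of $A$.
\end{enumerate}
\end{thm}

Other scalars need no separate treatment.
Almost representations of $A$ over $\F=\C$ or $\bH$ are the same as real almost representations of $A\otimes\F^{\mathrm{op}}$.
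A complex algebra $B$ may be regarded as real, and then $\K(B)=K_0(B;\Lambda)$.

A \emph{real NCCW complex} is an algebra $A_n$ obtained from a finite-dimensional real algebra $A_0$ by unital pullbacks
\[
A_k=C(D^k,F_k)\oplus_{C(S^{k-1},F_k)}A_{k-1},
\]
where each $F_k$ is a finite-dimensional real $C^*$-algebra.
A simple summand $M_m(\F)$ of $F_k$ is a \emph{$k$-cell}, called real, complex or quaternionic according to $\F$.
A disc with a flip or a rotation can be subdivided into fixed cells and interchanged pairs of cells, and the pairs become complex cells.
So the two-cells proposed in \cite{LS} are all included.

\begin{thm}\label{thm:NCCW}
Let $A$ be a real NCCW complex.
\begin{enumerate}
\item[(a)] $K$-theory is the only obstruction for $A$ if and only if the real cells have dimension at most $4$ and the complex and quaternionic cells have dimension at most $2$.
\item[(b)] $A$ is matricially stable if and only if these bounds hold and the finite-dimensional representations generate $KK(A,\R)$.
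\item[(c)] If $A$ has dimension at most $2$, an almost representation lifts if and only if its index on every $2$-cell vanishes.
The index is an integer for a complex cell, lies in $\Z/2$ for a quaternionic cell, and is always zero for a real cell.
\end{enumerate}
\end{thm}

This covers any finite group of unitary and antiunitary symmetries acting cellularly on a finite complex.
The cells of the crossed product are then the irreducible corepresentations of the stabilizers, with their Wigner types.
The case $A=C([0,1]^d,\R)$ shows that Lin's theorem holds for $d$ real symmetric matrices exactly when $d\le4$.

Both theorems follow from our main result, Theorem~\ref{thm:lifting}, which decides whether any one almost representation lifts.
The difficulty is that different parts of the spectrum can carry multiplicities of different orders of magnitude.
We attach an index to each part and each order of magnitude, and show that these \emph{local indices} are a complete set of obstructions.
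The proof uses ultraproducts and gives no estimates.

Several ideas are borrowed.
Absorbing a small corner into a large representation is the method of \cite{GL,Lin08}.
Stable uniqueness is due to Lin \cite{Lin02} and to Dadarlat and Eilers \cite{DE}, and realizing $K$-homology classes by almost representations follows Dadarlat \cite{Dad}.
The degree $4$ comes from the Anderson duality of $KO$ \cite{Yos}.
Our contribution is the local indices and the induction on orders of magnitude, which removes the added summand and the assumption on the spectrum.

\section{Restating the problem}

Algebras are real, and homomorphisms are $*$-homomorphisms that need not be unital.
The letters $A$ and $B$ denote separable unital subhomogeneous algebras, and $\nu$ bounds the dimensions of their irreducible representations.
We write $\Rep_d(A)$ for the compact space of unital homomorphisms $A\to M_d(\R)$.
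Let $\bK$ be the compact operators on real $\ell^2$.
A \emph{representation} is a homomorphism into $\bK$, and its dimension is the rank of the image of the unit.

Fix a free ultrafilter $\omega$ on a countable set; ``almost all $n$'' refers to $\omega$.
Let $\cQ=\bK^\omega$ be the norm ultrapower.
Every separable subalgebra of $\cQ$ lies in a corner $\prod_\omega M_{d_n}(\R)$, so almost representations are just homomorphisms into $\cQ$.
We form direct sums in the usual way, and write $\cong$ for conjugacy by a sequence of orthogonal operators.
A homomorphism $\psi\colon A\to\cQ$ is \emph{liftable} if it is given by a sequence of representations $\psi_n$.

We often use the following \emph{diagonal argument}.
Suppose that, for every $k$, almost all $n$ admit an object satisfying the first $k$ of a list of conditions.
Then we can choose one object for each $n$ so that every condition holds for almost all $n$.
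For example, a pointwise limit of liftable homomorphisms is liftable.

A \emph{scale} is a sequence $r=(r_n)$ with $r_n\ge1$.
The symbols $o(r)$ and $O(r)$ are understood along $\omega$.
Let $J_r$ and $L_r$ consist of the elements of $\cQ$ with a representative of rank $o(r)$ and $O(r)$, respectively.
Put
\[
H_r=\{h\in\Z^\omega: h=o(r)\}.
\]
By the diagonal argument $J_r$ is a closed ideal, and each of its separable subsets lies in a corner $eJ_re$ with $e$ a projection in $J_r$.
If $r$ is bounded along $\omega$, then $J_r=0$ and $H_r=0$.
We also set $J_\infty=\cQ$ and $H_\infty=\Z^\omega$.

A projection in $L_r/J_r$ is called \emph{$r$-finite}.
Its corner in $\cQ/J_r$ is a tracial ultraproduct of real matrix algebras, and so is a real von Neumann algebra.
Any finite subset of $L_r/J_r$ lies in such a corner.
Hence range projections and finite joins exist in $L_r/J_r$.

The structure theory of real von Neumann algebras of type I \cite{ARU} gives
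\begin{equation}\label{eq:bidual}
B^{**}\cong\bigoplus_{i=1}^{l} C(\Omega_i,M_{m_i}(\F_i)),
\end{equation}
with each $\Omega_i$ compact and totally disconnected and each $\F_i\in\{\R,\C,\bH\}$.

\begin{lem}\label{lem:vN}
Every homomorphism from $B$ to a real von Neumann algebra kills $N(B)$.
\end{lem}

\begin{proof}
It factors through $B^{**}$.
The group $\K(C(\Omega,M_m(\F)))$ consists of the locally constant functions from $\Omega$ to $\K(\F)$, and the irreducible representation of $\F$ identifies $\K(\F)$ with $\Lambda$.
So finite-dimensional representations separate the points of $\K(B^{**})$, and $N(B)$ maps to zero there.
\end{proof}

\begin{defi}\label{def:index}
Let $\phi\colon A\to\cQ$ be a homomorphism, let $I$ be an ideal of $A$, and let $r$ be a scale.
Write $\bar\phi$ for $\phi$ modulo $J_r$.
The pair $(I,r)$ is \emph{admissible} if there is an $r$-finite projection $w$, commuting with $\bar\phi(A)$, such that $(1-w)\bar\phi(I)=0$.
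The \emph{local index}
\[
\ind_{I,r}(\phi)\colon N(A/I)\to\K(\cQ/J_r)
\]
is then the map induced by $(1-w)\bar\phi\colon A/I\to\cQ/J_r$.
\end{defi}

The choice of $w$ does not matter.
If $w'$ is another choice, then so is $w\vee w'$, because it is the range projection of $w+w'$.
The homomorphism $(w\vee w'-w)\bar\phi$ maps $A/I$ into a von Neumann algebra, so it kills $N(A/I)$ by Lemma~\ref{lem:vN}.

Our lifting theorem is the following.

\begin{thm}\label{thm:lifting}
A homomorphism $\phi\colon A\to\cQ$ is liftable if and only if $\ind_{I,r}(\phi)=0$ for every admissible pair $(I,r)$.
\end{thm}

As a real almost representation, the complexification of $\phi$ is $\phi\oplus\phi$.
The theorem locates the difference between the real and complex problems at a single scale.

\begin{cor}\label{cor:descent}
A homomorphism $\phi\colon A\to\cQ$ is liftable if and only if its complexification is liftable and $\ind_{I,1}(\phi)=0$ for every admissible pair $(I,1)$.
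When the complexification is liftable, these remaining indices have order at most two.
\end{cor}

Here is the plan of the proof.
In Section~\ref{sec:K} we show that a vanishing index lets us trade $\phi$ for a much smaller homomorphism, at the price of adding a representation.
In Section~\ref{sec:split} we show that $\phi$ is a liftable homomorphism plus a remainder that is negligible on every part of the spectrum.
In Section~\ref{sec:proofs} we shrink the remainder to zero in finitely many trades, and find the added representations inside the liftable part.

\section{From $K$-theory to unitary equivalence}\label{sec:K}

The main tool of this section is the following theorem.

\begin{thm}\label{thm:trade}
Let $s\le r$ be scales, let $B=A/I$, and let $\phi\colon A\to J_r$ be a homomorphism with $\phi(I)\subseteq J_s$.
Suppose that the induced homomorphism $\bar\phi\colon B\to J_r/J_s$ kills $N(B)$.
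Then there are liftable homomorphisms $\theta,\rho\colon B\to J_r$ and a homomorphism $\phi'\colon A\to J_s$ such that
\[
\phi\oplus\theta\cong\rho\oplus\phi' .
\]
\end{thm}

We first match the $KK$-class of $\bar\phi$ by representations, and then pass from $KK$-classes to unitary equivalence.

\subsection{Matching the class}

We work in the Kasparov category of separable real $C^*$-algebras, which is triangulated and has countable direct sums \cite{MN}.
For nonseparable $D$, the group $KK(B,D)$ means the direct limit over the separable subalgebras of $D$.
Coefficients are introduced by tensoring with a Moore object, so there is an exact sequence
\begin{equation}\label{eq:coeff}
0\to KO_j(B)\otimes\Lambda\to KO_j(B;\Lambda)\to\Tor(KO_{j-1}(B),\Lambda)\to0 .
\end{equation}

A \emph{finite cell object} is an object $C$ of the triangulated subcategory generated by $\R$.
The group $P(C)=KK(C,\R)$ is then finitely generated.
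The algebra $\C$ is the cone of $\eta\in KO_1(\R)$, and $\eta^3=0$.
So the five lemma gives a standard reduction \cite{Boe,BLR}: a natural transformation of homological or cohomological functors that is invertible on all suspensions of $\C$ is invertible on all finite cell objects.
We refer to this as \emph{testing on $\C$}.

\begin{lem}\label{lem:cells}
\leavevmode
\begin{enumerate}
\item[(a)] For a finite cell object $C$, the pairing $(x,\xi)\mapsto\xi_*x$ gives an isomorphism $\K(C)\cong\Hom(P(C),\Lambda)$.
\item[(b)] $B$ is the homotopy colimit of a sequence $C_1\to C_2\to\cdots$ of finite cell objects.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Both sides are homological, since $\Lambda$ is divisible, so we test on $\C$.
Both vanish on odd suspensions of $\C$, and even suspensions are equivalent to $\C$.
The group $P(\C)\cong\Z$ is generated by $\C\subset M_2(\R)$.
This inclusion induces realification $K_4(\C)\to KO_4(\R)$, which is an isomorphism.

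(b) The groups $KO_*(B)$ are countable.
Attaching cells one at a time, we obtain objects $C_k$ and a morphism from their homotopy colimit to $B$ that is an isomorphism on $KO_*$.
Its cone $T$ has $KO_*(T)=0$, and hence $K_*(T\otimes\C)=0$.
As $B\otimes\C$ is of type I, the algebra $T\otimes\C$ satisfies the universal coefficient theorem \cite{RS}, so it is $KK$-equivalent to zero.
Testing $C\mapsto KK_*(T,T\otimes C)$ on $\C$ shows that $T$ is zero.
\end{proof}

Fix such a sequence and put $P_k=P(C_k)$.
Every morphism from a finite cell object to $B$ factors through some $C_k$, and
\begin{equation}\label{eq:colim}
\K(B)=\varinjlim\Hom(P_k,\Lambda).
\end{equation}
If $P$ is a finitely generated abelian group with a word length $|\cdot|$, then $P\otimes H_r$ is the group of $\xi\in P^\omega$ with $|\xi_n|=o(r_n)$.
This is checked on cyclic groups.

\begin{lem}\label{lem:targets}
Let $D=J_r/J_s$ and $G=H_r/H_s$, where $s\le r\le\infty$.
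Alternatively, let $D=\prod_nM_{d_n}(\R)$ and let $G$ be the group of integer sequences bounded by a multiple of $(d_n)$.
For finite cell objects $C$ there are natural isomorphisms
\[
KK(C,D)\cong P(C)\otimes G,\qquad \K(D)\cong\Lambda\otimes G,
\]
under which $(\xi\otimes g)_*x=\xi_*x\otimes g$.
In the first case, moreover, $KK(B,D)\cong\varprojlim P_k\otimes G$.
\end{lem}

\begin{proof}
The group $G$ is torsion-free, and real projections of prescribed ranks define a homomorphism $G\to KO_0(D)$.
A product or ultraproduct of complex matrix algebras has $K_1=0$, and its $K_0$ is given by rank.
Taking unions of corners and using the six-term sequence, we get $K_0(D\otimes\C)=G$ and $K_1(D\otimes\C)=0$.
Testing on $\C$ shows that the product maps
\[
KK_*(C,\R)\otimes G\to KK_*(C,D),\qquad KO_*(C)\otimes G\to KO_*(C\otimes D)
\]
are isomorphisms.
The second passes to homotopy colimits, and in particular to the Moore object of $\Lambda$.

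By the Milnor sequence, it remains to see that $\varprojlim^1 KK_1(C_k,\R)\otimes G=0$.
Since $\varprojlim^1$ is right exact, we may take $G=H_r$.
Given $a_k\in KK_1(C_k,\R)\otimes H_r$, we must solve $b_k-b_{k+1}|_{C_k}=a_k$ with every $b_k$ of length $o(r)$.
Any finitely many of these equations can be solved, and the diagonal argument solves them all.
\end{proof}

For the product algebra, $\Lambda\otimes G$ embeds in $\prod_n\Lambda$ by the coordinate maps, because $G$ is pure in $\prod_n\Z$.
So \emph{liftable homomorphisms kill null classes}.
By naturality we also see that the class in $P_k\otimes H_r$ of a liftable $\psi\colon B\to J_r$ is the sequence of classes $[\psi_n]|_{C_k}$.

\begin{prop}\label{prop:match}
If $\bar\phi\colon B\to J_r/J_s$ kills $N(B)$, then there are liftable homomorphisms $\psi^\pm\colon B\to J_r$ with $[\bar\phi]+[\psi^-]=[\psi^+]$ in $KK(B,J_r/J_s)$.
\end{prop}

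\begin{proof}
Let $G=H_r/H_s$, and let $f_k\in P_k\otimes H_r$ represent the restriction of $[\bar\phi]$ to $C_k$.
Let $R_k\subseteq P_k$ be generated by the classes of the representations of $B$.
Each $\lambda\in\Hom(P_k/R_k,\Lambda)$ defines a null class of $B$, so $(\lambda\otimes1)f_k=0$ in $\Lambda\otimes G$.
The group $P_k/R_k$ embeds in a finite power of $\Lambda$, and $G$ is flat.
Hence $f_k$ vanishes in $(P_k/R_k)\otimes G$.

Thus, modulo $P_k\otimes H_s$, the element $f_k$ is a finite sum of classes of representations with coefficients in $H_r$.
Separating positive and negative coefficients, we find representations $\psi^\pm_n$ such that, for almost all $n$,
\[
\dim\psi_n^\pm\le r_n/k,\qquad
\bigl|f_{i,n}+[\psi_n^-]|_{C_i}-[\psi_n^+]|_{C_i}\bigr|\le s_n/k\quad(i\le k).
\]
The diagonal argument gives one choice that works for every $k$.
The last assertion of Lemma~\ref{lem:targets} finishes the proof.
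\end{proof}

\subsection{Stable uniqueness}

Let $\Theta$ be the direct sum of a separating sequence of representations of $B$ and the zero map into $M_1(\R)$, each repeated infinitely often.
For a separable unital algebra $D$, we let $\Theta$ act by scalar matrices on the Hilbert module $H_D=\ell^2\otimes D$.
A \emph{block projection} is the projection onto an initial finite sum of the summands.

We use two theorems of Kasparov, who proved them for real as well as complex algebras.
The first is applied to the unitization of the nuclear algebra $B$.
\begin{enumerate}
\item[(K1)] For any homomorphism $\gamma\colon B\to\cL(E)$, with $E$ a countably generated Hilbert $D$-module, there are unitaries $v_m\colon E\oplus H_D\to H_D$ such that $v_m(\gamma\oplus\Theta)(b)v_m^*-\Theta(b)$ is compact and tends to $0$ for every $b$ \cite[Theorem 6]{Kas1}.
\item[(K2)] Kasparov modules with the same class become operator homotopic after degenerate modules are added \cite[\S6]{Kas2}.
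\end{enumerate}

The next proposition is the real form of a theorem of Dadarlat and Eilers \cite{DE}.

\begin{prop}\label{prop:unique}
Let $D$ be separable and unital, and let $\alpha,\beta\colon B\to D$ have the same class in $KK(B,D)$.
Given a finite set $\cF\subset B$ and $\e>0$, there are a homomorphism $\theta\colon B\to M_m(\R)$ and a partial isometry $u\in M_{m+1}(D)$ from $\alpha(1)\oplus1_m$ to $\beta(1)\oplus1_m$ with
\[
\|u(\alpha(b)\oplus\theta(b))u^*-\beta(b)\oplus\theta(b)\|<\e\qquad(b\in\cF).
\]
\end{prop}

\begin{proof}
Apply (K2) to the module given by $\alpha$, $\beta$ and the zero operator, and cut down by the unit of $B$.
We obtain a unital $\gamma\colon B\to\cL(E)$ and a norm continuous path
\[
F_t\colon\alpha(1)D\oplus E\to\beta(1)D\oplus E .
\]
Modulo compacts, each $F_t$ is a unitary intertwining $\alpha\oplus\gamma$ and $\beta\oplus\gamma$.
Also $F_0=0\oplus1$, and $F_1$ is a unitary that intertwines exactly.

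Modulo compacts, $F_tF_1^*$ is a path of unitaries in the commutant of $\beta\oplus\gamma$, ending at $1$.
So $F_0F_1^*$ agrees modulo compacts with a product $\exp(h_1)\cdots\exp(h_l)$, where the $h_i$ are skew-adjoint and commute with $\beta\oplus\gamma$ modulo compacts.
Take $e$ from an approximate unit of the compacts that is quasicentral for $\beta\oplus\gamma$, and put
\[
W=\prod_{i=1}^l\exp\bigl((1-e)h_i(1-e)\bigr)\,F_1 .
\]
This is a unitary, and $W-(0\oplus1)$ is compact.
The commutator of $(1-e)h_i(1-e)$ with each $(\beta\oplus\gamma)(b)$ tends to zero along the approximate unit.
Hence we can make $W$ intertwine on $\cF$ as well as we like.

Now add $\Theta$ to both sides and conjugate by $1\oplus v_m$, with $v_m$ as in (K1).
We get a unitary $W'\colon\alpha(1)D\oplus H_D\to\beta(1)D\oplus H_D$ that almost intertwines $\alpha\oplus\Theta$ and $\beta\oplus\Theta$, with $W'-(0\oplus1)$ compact.
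For a large block projection $p$, the compression of $W'$ by $1\oplus p$ is almost unitary and still almost intertwines.
Let $u$ be its polar part, and let $\theta=p\Theta$.
\end{proof}

\begin{lem}\label{lem:trim}
Let $\rho_n$ be representations of $A$ for which the algebras $\rho_n(A)$ have bounded dimension.
Given $x_1,\dots,x_l\in J_s$, there is a projection $p\in J_s$ with $x_ip=x_i$ for all $i$, and with $p_n$ commuting with $\rho_n(A)$.
\end{lem}

\begin{proof}
Choose representatives of rank $o(s)$.
Let $p_n$ project onto the span of the ranges of the $x_{i,n}^*$ and their images under $\rho_n(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trade}]
Take $\psi^\pm$ from Proposition~\ref{prop:match}.
The classes of $\bar\phi\oplus\psi^-$ and $\psi^+$ agree in some separable subalgebra $D$ of $J_r/J_s$.
We may assume that $D$ has a unit, and that this unit is the image of a projection $e\in J_r$.

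Fix a finite set $\cF\subset A$ and $\e>0$, and let Proposition~\ref{prop:unique} provide $\theta_0$ and $u$.
Then
\[
\theta=\psi^-\oplus(\theta_0\otimes e),\qquad\rho=\psi^+\oplus(\theta_0\otimes e)
\]
are liftable homomorphisms from $B$ to $J_r$.
Lift $u$ to a sequence of finite rank operators, and extend their polar parts to orthogonal operators.
These conjugate $\phi\oplus\theta$ to a homomorphism $\sigma$ with $\operatorname{dist}(\sigma(a)-\rho(a),J_s)<\e$ for $a\in\cF$.

Replace each irreducible summand of $\rho_n$ by a nearby member of a fixed finite net in $\bigsqcup_{d\le\nu}\Rep_d(B)$.
This changes $\rho$ by less than $\e$ on $\cF$, and makes the dimension of $\rho_n(B)$ bounded.
For $a\in\cF$ write $\sigma(a)-\rho(a)=x_a+y_a$, with $x_a\in J_s$ and $\|y_a\|<2\e$.
Apply Lemma~\ref{lem:trim} to the $x_a$, and replace $\rho$ by $\rho(1-p)$.
Then
\[
\|\sigma(a)(1-p)-\rho(a)\|<2\e\qquad(a\in\cF).
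\]

Apply the diagonal argument to this estimate, together with the conditions that $\theta$ and $\rho$ have dimension $o(r)$ and that $p$ has rank $o(s)$.
We obtain $\theta$, $\rho$, $p$ and $\sigma\cong\phi\oplus\theta$ with $\sigma(a)(1-p)=\rho(a)$ for all $a\in A$.
Taking adjoints shows that $p$ commutes with $\sigma(A)$.
Put $\phi'=p\sigma$.
\end{proof}

\subsection{Realizing obstructions}

By \eqref{eq:colim}, $\K(B)$ is a module over $\End(\Lambda)$, naturally in $B$.
So $N(B)$ is a submodule, and so is the image of $N(A)$ when $B$ is a quotient of $A$.

\begin{prop}\label{prop:realize}
Let $Z$ be a submodule of $N(B)$, and let $x\in N(B)\setminus Z$.
Then some almost representation of $B$ kills $Z$ but not $x$.
\end{prop}

\begin{proof}
List the countable group $Z$ as $z_1,z_2,\dots$.
After passing to a subsequence of the $C_l$, we can represent $x,z_1,\dots,z_l$ by $\lambda^l_0,\dots,\lambda^l_l\in\Hom(P_l,\Lambda)$, compatibly in $l$.
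Suppose that $\lambda^l_0$ vanished on $\bigcap_{i\ge1}\ker\lambda_i^l$.
Since $\Lambda$ is divisible, it would be an $\End(\Lambda)$-combination of the other $\lambda_i^l$, and $x$ would lie in $Z$.
So there is $\xi_l\in P_l$ with $\lambda_0^l(\xi_l)\ne0$ and $\lambda_i^l(\xi_l)=0$ for $1\le i\le l$.

The sequences $(\xi_l|_{C_k})_l\in P_k\otimes\Z^\omega$ are compatible, so by Lemma~\ref{lem:targets} they define $y\in KK(B,\cQ)$.
In $\K(\cQ)=\Lambda\otimes\Z^\omega\subseteq\Lambda^\omega$ we have $y_*x\ne0$ and $y_*Z=0$.

The class $y$ comes from a separable unital subalgebra $D$ of $\cQ$.
Represent it by homomorphisms $\alpha,\gamma\colon B\to\cL(H_D)$ with compact difference; see \cite{BLR} for this picture of real $KK$-theory.
With $v_m$ as in (K1), put $\alpha_m=v_m(\alpha\oplus\Theta)v_m^*$.
Each $\alpha_m(b)-\Theta(b)$ is compact.
So we can choose block projections $p_m$ with $\|(\alpha_m(b)-\Theta(b))(1-p_m)\|\to0$ for all $b$.

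In the ultrapower $\cL(H_D)^\omega$, the projection $p=(p_m)$ commutes with $\alpha'=(\alpha_m)$ and with $\Theta$, and these two homomorphisms agree on $1-p$.
The pair $(\alpha',\Theta)$ is conjugate by $(v_m)$ to the constant pair $(\alpha\oplus\Theta,\gamma\oplus\Theta)$.
Hence $[p\alpha']-[p\Theta]$ is the image of $y$ in $KK(B,(\bK\otimes D)^\omega)$.

Using $\bK\otimes\bK\cong\bK$, map $(\bK\otimes D)^\omega$ into $\cQ^\omega=\bK^{\omega\otimes\omega}$.
There $p\Theta$ is liftable, so it kills $N(B)$.
Therefore $p\alpha'$ induces on $N(B)$ the map $y_*$ followed by the diagonal embedding $\Lambda^\omega\to\Lambda^{\omega\otimes\omega}$.
\end{proof}

\section{Splitting off representations}\label{sec:split}

No $K$-theory is needed in this section.

\begin{thm}\label{thm:split}
Let $\phi\colon A\to\cQ$ be a homomorphism, and let $\mathcal S$ be a countable set of positive elements of $A$.
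Then $\phi=\psi\oplus\phi'$, where $\psi=(\psi_n)$ is liftable and
\[
\phi'(c)\in J_{t(c)},\qquad t(c)_n=1+\rank\psi_n(c),
\]
for every $c\in\mathcal S$.
\end{thm}

We first handle one element and one threshold.

\begin{lem}\label{lem:split}
Let $c\in A$ be positive and let $\delta>0$.
Then $\phi=\rho\oplus\phi'$, where $\rho$ is liftable and $(\phi'(c)-\delta)_+\in J_t$ for $t_n=1+\rank\rho_n(c)$.
\end{lem}

\begin{proof}
Choose a positive representative of $\phi(c)$.
Let $q_n$ be its spectral projection for $[\delta,\infty)$, and let $r_n=\rank q_n$.
If $q=(q_n)$ is zero in $\cQ$, take $\rho=0$.
Otherwise we may regard $r$ as a scale.
The algebra $E=L_r/J_r$ has the faithful trace $\tau(x)=\lim_\omega\operatorname{Tr}(x_n)/r_n$, computed on representatives of rank $O(r)$.
Let $\cH$ be its completion in the norm $\tau(x^*x)^{1/2}$.
Left multiplication represents $E$ isometrically on $\cH$.
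It also gives an action of $A$ through $\phi$, which extends normally to $A^{**}$.

We claim that $A^{**}E\subseteq E$, as operators on $\cH$.
Let $b\in A^{**}$ and $x\in E$.
Kaplansky's density theorem gives a bounded sequence $a_k\in A$ with $\phi(a_k)x\to bx$ in $\cH$.
The elements $\phi(a_k)x$ have representatives of uniformly bounded norm, whose ranks are at most those of a fixed representative of $x$.
By the diagonal argument their limit is an element $y$ of $E$.
The action of $A^{**}$ commutes with right multiplication by $E$, so $bx=y$ as operators.

Fix a finite set $\cF\subset A$ and $\e>0$.
Partition the spaces in \eqref{eq:bidual} into small clopen sets, and evaluate at one point of each.
This gives a finite-dimensional unital subalgebra $M\subset A^{**}$ and a unital homomorphism $\pi\colon A\to M$ with $\|\pi(a)-a\|<\e$ for $a\in\cF$.
Let $e\in E$ be the join of the range projections of the elements $fq$, where $f$ runs over a basis of $M$.
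Then $e\ge q$ in $E$, and $e\cH$ is invariant under $M$.
So $f\mapsto fe$ is a homomorphism from $M$ to $eEe$.

This homomorphism lifts to a sequence of representations of $M$ of dimension $O(r)$.
Indeed, we can lift a system of matrix units, and the imaginary units of $\C$ or $\bH$, one at a time by spectral projections and polar decompositions, losing rank $o(r)$ at each step.
Composing with $\pi$, we get a liftable $\rho$ for which the $\rho_n(A)$ have bounded dimension and
\[
(1-\rho(1))q\in J_r,\qquad\operatorname{dist}\bigl(\phi(a)\rho(1)-\rho(a),J_r\bigr)<\e\quad(a\in\cF).
\]
By Lemma~\ref{lem:trim}, we can discard a summand of $\rho$ of dimension $o(r)$ so that $\|\phi(a)\rho(1)-\rho(a)\|<\e$ for $a\in\cF$.

The diagonal argument now gives a liftable $\rho$ with $(1-\rho(1))q\in J_r$ and $\phi(a)\rho(1)=\rho(a)$ for all $a$.
Thus $\phi=\rho\oplus\phi'$.
Modulo $J_r$ we have $\rho(1)\ge q$, and so
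\[
\|\phi'(c)\|\le\delta,\qquad q\rho(c)q\ge\delta q\qquad\text{in }\cQ/J_r .
\]
The first inequality says that $(\phi'(c)-\delta)_+\in J_r$.
The second gives $\rank\rho_n(c)\ge r_n/2$ for almost all $n$, so $J_r\subseteq J_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Apply the lemma successively to finitely many pairs $(c,1/k)$ with $c\in\mathcal S$.
Each time apply it to the previous remainder, working on the orthogonal complement of the representations already removed.
Earlier conclusions persist, since the remainder is only cut down and the ranks of the liftable part only grow.

So for any finitely many $a\in A$, $c\in\mathcal S$ and $k$, there are representations $\psi_n$ with the following two properties for almost all $n$.
First, $\|\phi(a)_n\psi_n(1)-\psi_n(a)\|\le1/k$.
Second, the compression of $\phi(c)_n$ to $1-\psi_n(1)$ is within $2/k$ of an operator of rank at most $t(c)_n/k$.
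The diagonal argument completes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
\emph{Necessity.}
Let $\phi=(\phi_n)$ be liftable, let $(I,r)$ be admissible with projection $w$, and let $x\in N(A/I)$.
Choose a strictly positive $c\in I$, and let $I_t$ be the ideal generated by $(c-t)_+$.

By continuity of $K$-theory, $x$ lifts to some $x_0\in\K(A/I_{t_0})$.
The function $\pi\mapsto\pi_*x_0$ is locally constant on the compact space $\bigsqcup_{d\le\nu}\Rep_d(A/I_{t_0})$, and vanishes where $\pi(c)=0$.
So for some $t\in(0,t_0]$ it vanishes where $\|\pi(c)\|\le t$.
Thus $x$ lifts to $N(A/I_t)$.

Let $w'_n$ project onto the sum of the irreducible summands $\pi$ of $\phi_n$ with $\|\pi(c)\|>t$.
Admissibility gives $\phi(c)\in L_r$, so $\phi_n(c)$ has $O(r)$ eigenvalues above $t$.
Hence $w'$ has rank $O(r)$.
Both $w$ and $w'$ can be used to compute $\ind_{I_t,r}(\phi)$.
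But $(1-w')\phi$ is a liftable homomorphism of $A/I_t$, so this index is zero.
Therefore $\ind_{I,r}(\phi)(x)=0$.

\emph{Sufficiency.}
Suppose that all local indices vanish.
Fix a finite set $\cF\subset A$ and $\e>0$.
It is enough to find a liftable homomorphism within $\e$ of $\phi$ on $\cF$.

Cover $\bigsqcup_{d\le\nu}\Rep_d(A)$ by closed sets $X_1,\dots,X_m$.
We require that each lies in one $\Rep_d(A)$, and that any two of its members differ by at most $\e$ on $\cF$.
For $S\subseteq\{1,\dots,m\}$, let $I_S$ be the common kernel of the members of $\bigcup_{i\in S}X_i$.
Apply Theorem~\ref{thm:split} to strictly positive elements of these finitely many ideals, and write $\phi=\psi\oplus\phi_1$.

Decompose $\psi_n$ into irreducibles, choose orthonormal bases, and assign each summand to a set $X_i$ that contains it.
Let $r^i_n$ be one more than the number of summands assigned to $X_i$.
Renumber the sets so that $r^1\ge\dots\ge r^m$ for almost all $n$, and put $r^{m+1}=1$.
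Write
\[
I_j=I_{\{1,\dots,j\}},\qquad B_j=A/I_j,\qquad J^j=J_{r^j}.
\]
Then $I_0=A$, $I_m=0$ and $J^{m+1}=0$.

Let $w_j$ project onto the summands of $\psi$ assigned to the $X_i$ with $i>j$.
It has rank $O(r^{j+1})$, and all other summands vanish on $I_j$.
By the choice of $\psi$,
\begin{equation}\label{eq:small}
\phi_1(I_j)\subseteq J^{j+1}\qquad(0\le j\le m).
\end{equation}
Now $(1-w_j)\phi=(1-w_j)\psi\oplus\phi_1$, and the first summand is a liftable homomorphism of $B_j$.
So $(I_j,r^{j+1})$ is admissible, and the hypothesis says that
\begin{equation}\label{eq:kills}
\text{the map $B_j\to\cQ/J^{j+1}$ induced by $\phi_1$ kills $N(B_j)$.}
\end{equation}

We construct homomorphisms $\phi_j\colon A\to J^j$ and liftable homomorphisms $\theta_j,\rho_j\colon B_j\to J^j$ such that
\begin{equation}\label{eq:step}
\phi_1\oplus\theta_1\oplus\dots\oplus\theta_{j-1}\cong\rho_1\oplus\dots\oplus\rho_{j-1}\oplus\phi_j .
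\end{equation}
The case $j=1$ is \eqref{eq:small} for $I_0$.
Suppose that \eqref{eq:step} holds for some $j\le m$.
For $i<j$, the maps $\theta_i$ and $\rho_i$ are liftable homomorphisms of $B_j$, since $B_i$ is a quotient of $B_j$.
So \eqref{eq:small} and \eqref{eq:kills} hold with $\phi_j$ in place of $\phi_1$ for this $j$.

The map $\K(J^j/J^{j+1})\to\K(\cQ/J^{j+1})$ is injective, by Lemma~\ref{lem:targets} and because $\Z^\omega/H_{r^j}$ is torsion-free.
Hence Theorem~\ref{thm:trade} applies to $\phi_j$, and provides $\theta_j$, $\rho_j$ and $\phi_{j+1}$.
At the end $\phi_{m+1}=0$.
So $\phi_1\oplus\theta$ is liftable, where $\theta=\theta_1\oplus\dots\oplus\theta_m$.

It remains to find $\theta$ inside $\psi$.
The algebra $B_j$ embeds in a direct sum of algebras $C(X_i,M_{d_i}(\R))$ with $i\le j$.
So each of its irreducible representations is contained in a member of some $X_i$ with $i\le j$.
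(For the complexifications this follows by extending pure states, and a nonzero complex intertwiner yields a nonzero real one.)
Choose such a member for every irreducible summand of every $\theta_{j,n}$.

The dimension of $\theta_j$ is $o(r^j)$, and $r^j\le r^i$ for $i\le j$.
Thus the number of members chosen from $X_i$ is $o(r^i)$, and so is at most $r^i_n-1$ for almost all $n$.
We may therefore substitute them for distinct summands of $\psi_n$ assigned to $X_i$.
This changes $\psi$ by at most $\e$ on $\cF$, into a homomorphism equivalent to $\psi'\oplus\theta$ with $\psi'$ liftable.
So on $\cF$, the map $\phi$ is within $\e$ of a conjugate of the liftable homomorphism $\psi'\oplus\theta\oplus\phi_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:descent}]
We have $\ind_{I,r}(\phi\oplus\phi)=2\ind_{I,r}(\phi)$.
If $r$ is unbounded, then $H_r$ contains $\Z$, so $\Z^\omega/H_r$ is a rational vector space.
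By Lemma~\ref{lem:targets} the same is true of $\K(\cQ/J_r)$.
Bounded scales give the same indices as $r=1$.
Now apply Theorem~\ref{thm:lifting} to $\phi\oplus\phi$ and to $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
If every $N(B)$ is zero, then so is every local index, and $A$ is matricially stable.
Next suppose that $\phi$ kills $N(A)$.
In the notation of Definition~\ref{def:index}, the map $w\bar\phi$ kills $N(A)$ by Lemma~\ref{lem:vN}.
So $\ind_{I,r}(\phi)$ vanishes on the image of $N(A)$ in $N(A/I)$.
If these images are always everything, then $\phi$ is liftable.

For the converses, let $B=A/I$.
Take $Z=0$ in case (a), and let $Z$ be the image of $N(A)$ in case (b).
If $Z\ne N(B)$, Proposition~\ref{prop:realize} gives an almost representation of $B$ that kills $Z$ but not $N(B)$.
Regarded as an almost representation $\phi$ of $A$, it has $\ind_{I,1}(\phi)\ne0$, so it does not lift.
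In case (b) it also kills $N(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NCCW}]
Put $\K_j(\F)=KO_{4+j}(\F;\Lambda)=\K(C_0(\R^j,\F))$.
Let $d(\R)=4$ and $d(\C)=d(\bH)=2$.
By \eqref{eq:coeff} and Bott's table,
\[
\K_j(\F)=0\quad(0<j<d(\F)),\qquad
\K_4(\R)=\K_2(\C)=\Lambda,\qquad\K_2(\bH)=\Z/2 .
\]

(a) Suppose that a cell $M_m(\F)$ has dimension greater than $d=d(\F)$.
Restricting to a small ball in this cell, and then to its boundary, gives surjections
\[
A\to C(D^{d+1},M_m(\F))\to C(S^d,M_m(\F)).
\]
The middle algebra has no nonzero null classes, while the null classes of the last form the group $\K_d(\F)\neq0$.
By Theorem~\ref{thm:stable}, $K$-theory is not the only obstruction.

Now assume the dimension bounds.
We show by induction on $k$ that $N(A_k)\to N(B)$ is onto for each quotient $B$ of $A_k$.
Finite-dimensional algebras have no nonzero null classes, so let $k\ge1$.
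Let $U=C_0(\R^k,F_k)$ be the kernel of $A_k\to A_{k-1}$.
Every irreducible representation of $A_k$ is homotopic to one that factors through $A_{k-1}$.
So a class in $\K(A_k)$ is null exactly when its image in $\K(A_{k-1})$ is null.

The obstruction to lifting a class from $\K(A_{k-1})$ to $\K(A_k)$ lies in a sum of groups $\K_{k-1}(\F)$, one for each $k$-cell.
These vanish when $2\le k\le d(\F)$, and $N(A_0)=0$.
Hence $N(A_k)\to N(A_{k-1})$ is onto.

Let $V$ be the image of $U$ in $B$, and let $x\in N(B)$.
The algebra $B/V$ is a quotient of $A_{k-1}$.
By induction, after subtracting a class from $N(A_k)$, we may assume that $x$ comes from some $z\in\K(V)$.
Here $V$ is a sum of algebras $C_0(Y,M_m(\F))$, with $Y$ closed in $\R^k$.
The class $z$ vanishes at each point of each $Y$, because point evaluations extend to $B$.

In the Atiyah--Hirzebruch spectral sequence, the terms contributing to $\K(C_0(Y,\F))$ are the \v Cech groups $H^j_c(Y;\K_j(\F))$ with $j\le k$.
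Only $j=0$ and $j=d=d(\F)$ can occur, and $z$ has no component in degree $0$.
So the part of $z$ over $Y$ is zero if $k<d$, and comes from $H^d_c(Y;\K_d(\F))$ if $k=d$.
In the latter case restriction from $H^d_c(\R^d;\K_d(\F))$ is onto, since $H^{d+1}_c$ vanishes on $\R^d\setminus Y$.
By naturality, $z$ comes from $\K(U)$, which maps into $N(A_k)$.
This completes the induction, and Theorem~\ref{thm:stable} gives (a).

(b) By (a) and Theorem~\ref{thm:stable}, $A$ is stable exactly when the bounds hold and $N(A)=0$.
The algebra $A$ is a finite cell object.
So Lemma~\ref{lem:cells} gives $N(A)=\Hom(P(A)/R,\Lambda)$, where $R$ is generated by the classes of representations.
This group is zero exactly when $R=P(A)$.

(c) Since $\K_1(\F)=0$, we have $N(A_1)=0$.
So $N(A_2)$ is the image of $\K(C_0(\R^2,F_2))$.
The index of $\phi$ on a $2$-cell is the class of its restriction to $C=C_0(\R^2,M_m(\F))$.
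It lies in $KK(C,\cQ)=P(C)^\omega$, and $P(C)$ is $0$, $\Z$ or $\Z/2$ for $\F=\R$, $\C$ or $\bH$.
By Lemmas~\ref{lem:cells} and~\ref{lem:targets}, this class is zero exactly when $\phi$ kills $\K(C)$.
Now apply (a).
\end{proof}

\end{document}
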